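\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open problem}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\title{The Liouville quantum gravity metric from the spherical Coulomb gas at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

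\begin{abstract}
We consider $n$ points on the two-sphere with logarithmic repulsion at an arbitrary fixed inverse temperature $\beta>0$, the case $\beta=2$ being the spherical ensemble. We couple their potential with the Gaussian free field, with an error which is of order one at the microscopic scale and decays polynomially above it. We deduce that the conformal metric weighted by a power of the characteristic polynomial, multiplied by an exact power of $n$, is asymptotically bi-Lipschitz equivalent to the $\gamma$-Liouville quantum gravity metric, for every $\gamma\in(0,2)$. Once the potential is smoothed over polylogarithmically many points, the metric converges.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

The eigenvalues of the ratio of two independent complex Ginibre matrices form, after stereographic projection, a Coulomb gas on the two-sphere at inverse temperature $\beta=2$, see \cite{Kri}. For this gas, \cite{CGX} prove that the logarithm of the modulus of the characteristic polynomial is asymptotically Gaussian and log-correlated. They raise the questions of Gaussian multiplicative chaos and of other temperatures. Behind both is the expectation that the gas discretizes a Liouville quantum gravity (LQG) surface, whatever the temperature. Such a surface has an area measure, which is the chaos, and a distance. The distance is an infimum over paths, and is not accessible through moments of the characteristic polynomial.

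This work is about the distance, for all $\beta>0$. Our first main result is a strong approximation of the potential by the Gaussian free field (GFF), valid at all scales simultaneously. Our second main result says that the metric defined by the characteristic polynomial, with no regularization, is tight, and that its limit points are bi-Lipschitz equivalent to the LQG metric. As a corollary of the first result, we also get convergence to the LQG metric itself after a polylogarithmic smoothing. No determinantal structure and no decay of correlations is used.

\subsection{Spherical model at inverse temperature $\beta$}

Fix $\beta>0$. Let $(x_1,\ldots,x_n)$ be a random element of $(\S^2)^n$, where $\S^2\subset\R^3$ is the unit sphere, with density proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}|x_i-x_j|^\beta .
\end{equation}
With $d(x,y)=\frac12|x-y|$, the normalized potential is
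\[
X_n(x)=\sqrt\beta\Bigl(\sum_{i=1}^n\log d(x,x_i)+\frac n2\Bigr),\qquad x\in\S^2 .
\]
If $z_1,\ldots,z_n\in\C$ are the stereographic images of the points and $P_n(z)=\prod_i(z-z_i)$ is the characteristic polynomial, then $X_n$ is $\sqrt\beta\,(\log|P_n(z)|-\frac n2\log(1+|z|^2))$ minus its average over the sphere. We denote by $h$ the GFF on $\S^2$ with zero average. Its covariance is $-\log d(x,y)-\frac12$.

\subsection{Notation}
The constants $c,C>0$ depend only on $\beta$, and on $\gamma$ when a metric is involved. They may change from line to line, and $a\lesssim b$ means $a\le Cb$. We always assume that $n$ is large. We fix a smooth $\varphi:[0,\infty)\to[0,\infty)$ of integral one, positive on $[0,1)$ and zero elsewhere. We denote by $S_\varepsilon$ the averaging operator whose kernel is proportional to $\varphi(|x-y|^2/\varepsilon^2)$.

\subsection{Strong approximation by the free field}

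\begin{theorem}[Coupling with the GFF]\label{th:coupling}
For every $\beta>0$ and every $n$, there is a coupling of the gas \eqref{eq:gas} with $h$ such that for all $x\in\S^2$, $4n^{-1/2}\le\varepsilon\le1$ and $t\ge0$, denoting $N=n\varepsilon^2$,
\[
\P\Bigl(\sup_{|y-x|\le\varepsilon}|S_\varepsilon(X_n-h)(y)|\ge CN^{-1/160}+t\Bigr)\le\exp(-ctN^{1/4}).
\]
In particular, $\sup_{\S^2}|S_\varepsilon(X_n-h)|\to0$ in probability as soon as $\varepsilon\ge(\log n)^3/\sqrt n$.
\end{theorem}

Theorem \ref{th:coupling} is proved in Section \ref{se:coupling}, in a stronger multipoint form (Proposition \ref{pr:coupling}). The exponents are not optimized. It is an analogue for the Coulomb gas of the approximation of \cite{KMT}. Since the points have uniform intensity, taking $\varepsilon=4n^{-1/2}$ gives $\E|X_n(x)-S_\varepsilon h(x)|\le C$. The multipoint central limit theorem of \cite{CGX} follows, for all $\beta$. From now on $X_n$ and $h$ are coupled as in Proposition \ref{pr:coupling}.

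\subsection{The metric of the characteristic polynomial}

Fix $\gamma\in(0,2)$, let $d_\gamma$ be the dimension of $\gamma$-LQG, and set $\xi=\gamma/d_\gamma$ and $Q=\frac2\gamma+\frac\gamma2>2$. We denote by $D_h$ the $\gamma$-LQG metric of $h$ in the stereographic plane, and by $D_h^{\S}$ its version on the round sphere, see Section \ref{ss:lqg}. Our main object is
\[
D_n(x,y)=\inf_{P}\int_P\e^{\xi X_n}\,\dd s,\qquad x,y\in\S^2,
\]
where $P$ runs over the piecewise $\mathcal C^1$ paths from $x$ to $y$, and $\dd s$ is the round length. Up to a random factor, this is the distance of the conformal metric $|P_n(z)|^{\xi\sqrt\beta}(1+|z|^2)^{-1-n\xi\sqrt\beta/2}|\dd z|$.

\begin{theorem}[LQG metric up to constants]\label{th:metric}
For all $\beta>0$ and $\gamma\in(0,2)$, there are a constant $C$ and a sequence $\epsilon_n\to0$ such that, with probability tending to one, for all $x,y\in\S^2$,
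\[
C^{-1}D_h^{\S}(x,y)-\epsilon_n\le n^{\frac{1-\xi Q}2}D_n(x,y)\le CD_h^{\S}(x,y)+\epsilon_n .
\]
\end{theorem}

Theorem \ref{th:metric} is proved in Section \ref{se:metric}. It implies that the metrics $n^{(1-\xi Q)/2}D_n$ are tight for the uniform topology, hence for the Gromov--Hausdorff topology. Every limit point is a geodesic metric on $\S^2$, bi-Lipschitz equivalent to $D^{\S}_h$ with a deterministic constant. It therefore has Hausdorff dimension $d_\gamma$, by \cite{GP}. For instance, $\gamma=\sqrt{8/3}$ gives $\xi=1/\sqrt6$ and $\xi Q=5/6$. The weight $|P_n|^{\sqrt{\beta/6}}$ then produces distances of exact order $n^{-1/12}$, and limits of dimension four.

Theorem \ref{th:metric} is not a convergence statement, and we do not prove that the limit point is unique, see Section \ref{se:discussion}. Convergence does hold after smoothing. In the stereographic plane, let $X_n^\varepsilon$ be the convolution of $X_n$ with $(\pi\varepsilon^2)^{-1}\e^{-|z|^2/\varepsilon^2}$, and let $D_n^\varepsilon$ be the distance of $\e^{\xi X_n^\varepsilon(z)}|\dd z|$. Let $\mathfrak a_\varepsilon$ be the normalizing constants of Liouville first passage percolation.

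\begin{corollary}[Convergence after smoothing]\label{co:smooth}
Let $\beta>0$, $\gamma\in(0,2)$, and let $\varepsilon\to0$ with $\varepsilon\ge(\log n)^3/\sqrt n$. Then $\mathfrak a_\varepsilon^{-1}D_n^\varepsilon-D_h\to0$ in probability, locally uniformly on $\C\times\C$. Jointly, $\varepsilon^{\gamma^2/2}\e^{\gamma X_n^\varepsilon(z)}\dd^2z$ converges vaguely to the $\gamma$-LQG measure of $h$.
\end{corollary}

Corollary \ref{co:smooth} is proved in Section \ref{ss:deduce}.

\subsection{About earlier works}

For $\beta=2$, convergence of the potential to the GFF goes back to \cite{RV} and \cite{AHM}. Convergence of the powers of $|P_n|$ to multiplicative chaos is due to \cite{BDHK} for normal matrices, and to \cite{CL} for matrices with independent entries. For the planar gas at general $\beta$, the central limit theorem for smooth statistics is due to \cite{LS} and \cite{BBNY}, see also \cite{Ser}. The microscopic local law is due to \cite{AS}, and the leading order of the maximum of the potential to \cite{LLZ} and \cite{Pei}. These results do not determine distances. In fact, \cite{DZ} show that the distance exponent is not universal even among log-correlated Gaussian fields.

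The LQG metric was constructed from the mollified GFF by \cite{DDDF}, \cite{DFGPS} and \cite{GMu}. An up-to-constants comparison with its Gaussian approximations is proved by \cite{DG}. We are not aware of a published result relating it to a Coulomb gas.

\subsection{About the proofs}

We need estimates in many regions at once, with probabilities that multiply. The known single-region estimates are not enough, and Sections \ref{se:local} to \ref{se:coupling} are self-contained.

The local law (Section \ref{se:local}) comes from moving one particle and applying a maximum principle. This is inspired by the isotropic averaging and maximum principle of \cite{Tho1,Tho2} and by the sampling identities of \cite{AR}. Next we bound the nonlinear term of the Ward identity, called anisotropy in \cite{LS} and angle term in \cite{BBNY}. These works obtain its smallness from free energy expansions. In Section \ref{se:aniso} we show instead that a stressed disc can be rotated, then strained, so as to lower the energy. In Section \ref{se:coupling}, the GFF is built from the noise which drives the Langevin dynamics of the gas. The linearization of such dynamics is classical, see \cite{Spo}, and a related coupling appears for the sine-Gordon field in \cite{BH}. Finally, in Section \ref{se:metric}, the places where the coupling fails are organized into islands in the manner of \cite{Gac} and \cite{DRS}. They are bypassed with loops in annuli, following \cite{GMl} and \cite{DG}.

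\section{Known properties and notation}

\subsection{Microscopic coordinates}
From now on we work on the sphere $\Sigma\subset\R^3$ of area $n$, with area measure $\dd x$ and diameter $\mathsf d=\sqrt{n/\pi}$. The ball $B(x,r)=\{y\in\Sigma:|x-y|<r\}$ has area $\pi r^2$ for $r\le\mathsf d$. Let $G(x,y)=-\frac1{2\pi}\log|x-y|+\mathrm{const}$ be the Green function with zero average. With $b=2\pi\beta$, the gas has density proportional to $\e^{-bH}$, where $H=\sum_{i<j}G(x_i,x_j)$. We write $K*\nu=\int K(\cdot,y)\nu(\dd y)$ and
\[
\rho=\sum_i\delta_{x_i},\qquad q=\rho-\dd x,\qquad U=G*q,\qquad\text{so that}\quad-\Delta U=q .
\]
Then $X:=X_n=-\sqrt{2\pi b}\,U$. Similarly $h=-\sqrt{2\pi b}\,V$, where $V$ is Gaussian with covariance $G/b$.

\subsection{Decomposition into scales}
A function or kernel is \emph{$r$-smooth of size $M$} if its derivatives of order $j\ge0$ are bounded by $C_jMr^{-j}$. Only boundedly many derivatives will matter. For $1\le r\le\mathsf d/2$, the operator $S_r$ on $\Sigma$ has kernel $s_r(x,y)=(\pi r^2)^{-1}\varphi(|x-y|^2/r^2)$. Let $k_r(x,y)=\mathsf k_r(|x-y|^2)$, where $\mathsf k_r$ vanishes on $[r^2,\infty)$ and
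\begin{equation}\label{eq:kr}
t\,\mathsf k_r'(t)=-\frac1{4\pi(1-t/\mathsf d^2)}\int_{t/r^2}^\infty\varphi .
\end{equation}
Then $-\Delta k_r=\delta-s_r$, hence $F-S_rF=k_r*(-\Delta F)$ for every $F$. Moreover $0\le k_r\lesssim1+\log_+(r/|x-y|)$, and $k_r\ge c$ when $|x-y|\le r/2$.

Let $\cD=\{1,2,4,\ldots,r_n\}$, with $\mathsf d/4<r_n\le\mathsf d/2$. Set $g_r=k_{2r}-k_r$ for $r<r_n$, and $g_{r_n}=G-k_{r_n}$. Each $g_r$ is a function of $|x-y|^2$, is $r$-smooth of size one, and is supported in $|x-y|\le4r$. For $s\in\cD$,
\begin{equation}\label{eq:scales}
G=k_s+\sum_{r\ge s}g_r\qquad\text{and}\qquad S_sU=\sum_{r\ge s}g_r*q .
\end{equation}
Sums over scales always run over $\cD$.

\subsection{Local norms}
Let $\chi\in\mathcal C_c^\infty(\R^3)$ be equal to one on the ball of radius $2$, with support in the ball of radius $3$. For $p\in\Sigma$, $r\in\cD$ and $\omega\in\mathbb Z^3$, set $e_{p,r,\omega}(x)=\chi(\frac{x-p}r)\exp(\mathrm i\,\omega\cdot\frac{x-p}r)$. For a distribution $\nu$, define
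\[
N_r(p)=\sum_\omega\frac{|\langle q,e_{p,r,\omega}\rangle|}{(1+|\omega|)^{10}}
\qquad\text{and}\qquad
\|\nu\|_{p,r}=\sum_\omega\frac{|\langle\nu,e_{p,r,\omega}\rangle|}{(1+|\omega|)^{100}} .
\]
Let $f$ be $r$-smooth of size one and supported in $B(p,r)$. Extending it to $\R^3$ and expanding in Fourier series gives $|\langle q,f\rangle|\lesssim N_r(p)$ and $|\langle\nu,f\rangle|\lesssim\|\nu\|_{p,r}$. In the same way, $|\langle q,K*q\rangle|\lesssim N_r(p)N_{r'}(p')$ for a kernel of size one supported in $B(p,r)\times B(p',r')$, which is $r$-smooth in $x$ and $r'$-smooth in $y$. This uses twenty derivatives of $K$. For larger supports we use a partition of unity indexed by a fixed maximal $r/2$-separated set $\cN_r\subset\Sigma$.

\begin{quote}
Points $p_1,\ldots,p_m$ are \emph{$L$-sparse} if they are $100L$-separated and each ball of radius $r\ge L$ contains at most $100(1+\log(r/L))^2$ of them.
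\end{quote}

\subsection{The LQG metric}\label{ss:lqg}
Let $g$ be a whole-plane GFF plus a continuous function. By \cite[Theorems 1.1 and 1.2]{GMu}, $D_g$ is a continuous length metric on $\C$ with the following properties. Lengths in an open set are determined by the restriction of $g$ to this set. Adding a continuous function $f$ to $g$ multiplies the length element by $\e^{\xi f}$. If $g$ is a GFF plus a constant and $g^\varepsilon$ is its convolution with $(\pi\varepsilon^2)^{-1}\e^{-|z|^2/\varepsilon^2}$, then the distance of $\mathfrak a_\varepsilon^{-1}\e^{\xi g^\varepsilon}|\dd z|$ converges to $D_g$ in probability, locally uniformly. In that case $D_g$-bounded sets are bounded, see \cite{DFGPS}.

By \cite{GMc}, a conformal map $\psi$ pulls $D_g$-lengths back to $D_{g\circ\psi+Q\log|\psi'|}$-lengths. Hence the metrics $D_{h+Q\log(2/(1+|z|^2))}$, taken in stereographic charts, define a continuous length metric $D_h^{\S}$ on $\S^2$, which does not depend on the charts. In each such chart, $h$ is a whole-plane GFF plus a constant.

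\section{Local law in many regions}\label{se:local}

\begin{proposition}[Local law]\label{pr:local}
For all $r\in\cD$ and all $r/2$-separated points $p_1,\ldots,p_m$,
\[
\E\exp\Bigl(c\sum_{a=1}^mN_r(p_a)^2\Bigr)\le\exp\bigl(Cm\log^2(2r)\bigr).
\]
\end{proposition}

\subsection{Moving one particle}
For a smooth $f$, let $\E_f$ be the expectation for the gas tilted by $\e^{\langle q,f\rangle}$. Set
\[
U_f=U-f/b,\qquad\mu_f=1-\Delta f/b,\qquad U_f^i=U_f-G(\cdot,x_i),\qquad\text{so that}\quad-\Delta U_f=\rho-\mu_f .
\]
Given the other particles, $x_i$ has density proportional to $\e^{-bU_f^i}$. Exchanging $x_i$ and $y$ gives, for every $F\ge0$,
\begin{equation}\label{eq:exchange}
\E_f\sum_i\int F(x_i,y)\,\e^{b(U_f^i(x_i)-U_f^i(y))}\dd y=\E_f\sum_i\int F(y,x_i)\,\dd y .
\end{equation}
We have $(U_f^i-S_rU_f^i)(x_i)=\sum_{j\ne i}k_r(x_i,x_j)-k_r*\mu_f(x_i)+\frac1n\int k_r(x_i,y)\dd y$, and the last term is nonnegative. Take $F(x,y)=w(x)s_r(x,y)$ with $w\ge0$. The Jensen inequality yields
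\begin{equation}\label{eq:iso}
\E_f\sum_iw(x_i)\exp\Bigl(b\sum_{j\ne i}k_r(x_i,x_j)-b\,k_r*\mu_f(x_i)\Bigr)\le\E_f\sum_iS_rw(x_i).
\end{equation}

\begin{lemma}[Number of points]\label{le:count}
With $M_y=r^2\sup_{B(y,2r)}|\mu_f|$, we have, for all $p$,
\[
\bigl(\E_f\,\rho(B(p,3r))\bigr)^2\lesssim\sum_{y\in\cN_{r/2}}\e^{-|y-p|/r}(1+M_y)^2 .
\]
\end{lemma}

\begin{proof}
Let $n_y$ be the number of points in the Voronoi cell of $y\in\cN_{r/2}$, which has diameter at most $r/2$. Let $w$ be equal to $w_y=\e^{-|y-p|/r}$ on this cell, so that $S_rw\lesssim w$. Using $\e^t\ge t$ in \eqref{eq:iso}, we get
\[
\sum_yw_y\E_f\,n_y(n_y-1)\lesssim\sum_yw_y(1+M_y)\E_f\,n_y .
\]
By the Cauchy--Schwarz inequality, $\sum_yw_y\E_f\,n_y^2\lesssim\sum_yw_y(1+M_y)^2$.
\end{proof}

\begin{lemma}[Oscillation of the potential]\label{le:osc}
If $\frac12\le\mu_f\le\frac32$, then $u=S_1U_f$ satisfies, for all $x,y$,
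\[
|\E_f\,u(x)-\E_f\,u(y)|\lesssim\log(2+|x-y|).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:count}, unit balls contain $O(1)$ points on average. Fix $y$, and set $\lambda(x)=\log(2+|x-y|^2)$ and $w=\e^{-2\lambda}$, which has a bounded integral. Apply \eqref{eq:exchange} with $F(x,y')=w(x)s_1(y,y')$ and the Jensen inequality, and apply \eqref{eq:iso} with $r=1$. This shows that
\[
Y=\sum_iw(x_i)\Bigl(\e^{b(U_f^i(x_i)-S_1U_f^i(y))}+\e^{b\sum_{j\ne i}k_1(x_i,x_j)}\Bigr)
\]
satisfies $\E_fY\le C$. Set $\Xi=\log(1+Y)$, so that $\E_f\Xi\le C$. Both exponents in the $i$-th term are at most $2\lambda(x_i)+\Xi$. Now $U_f^i(x_i)\ge S_1U_f^i(x_i)-C$, and $|S_1G(\cdot,x_i)(x_i)-S_1G(\cdot,x_i)(y)|\lesssim\lambda(x_i)$. We obtain, for all $i$ and all $x$,
\begin{equation}\label{eq:atparticles}
u(x_i)\le u(y)+C(\lambda(x_i)+\Xi)\qquad\text{and}\qquad\rho(B(x,4))\le C(\lambda(x)+\Xi).
\end{equation}
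Let $\theta(x)=A\log(32A+|x-y|^2)$, with $A\ge1$ to be chosen. Then $|\Delta\theta|\le\frac14$ and $\theta\ge A\lambda$. Let $z$ be a maximum point of $u-\theta$. Since $\Delta u=S_1\mu_f-s_1*\rho$ is at least $\frac12$ at distance one or more from the particles, some $x_i$ lies in $B(z,1)$. The function $(u-\theta)(z)-(u-\theta)$ is nonnegative and vanishes at $z$. On $B(z,3)$ its Laplacian is bounded by $C(1+\rho(B(z,4)))$. The Harnack inequality and \eqref{eq:atparticles} give
\[
(u-\theta)(z)\le(u-\theta)(x_i)+C(\lambda(x_i)+\Xi)\le u(y)+C_1(\lambda(x_i)+\Xi)-A\lambda(x_i),
\]
where $C_1\geq1$ does not depend on $A$. Taking $A=C_1$, we get $u\le u(y)+\theta+C_1\Xi$ everywhere. It remains to take expectations, and to exchange the roles of $x$ and $y$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:local}}
Let $f_a$ be real and supported in $B(p_a,3r)$, with derivatives of order $j\le2$ bounded by $r^{-j}$. Let $f=\sum_at_af_a$. We claim that for all $t\in\R^m$,
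\begin{equation}\label{eq:subG}
\log\E\,\e^{\langle q,f\rangle}=\int_0^1\E_{\tau f}\langle q,f\rangle\,\dd\tau\lesssim\sum_a\bigl(t_a^2+|t_a|\log(2r)\bigr).
\end{equation}
By the Cauchy--Schwarz inequality, we may treat separately the case where all the $|t_a|$ are at least $c_1r^2$, and the case where they are all at most $2c_1r^2$. Here $c_1$ is a small constant.

In the first case, we use Lemma \ref{le:count} with $M_y\lesssim r^2+\sum_{|p_a-y|\le5r}|t_a|$. It gives
\[
\E_{\tau f}\langle q,f\rangle\lesssim\sum_a|t_a|\Bigl(r^2+\Bigl(\sum_{a'}\e^{-|p_a-p_{a'}|/r}t_{a'}^2\Bigr)^{1/2}\Bigr)\lesssim\sum_at_a^2 .
\]
In the second case, $\frac12\le\mu_{\tau f}\le\frac32$. With $u=S_1U_{\tau f}$,
\[
\langle q,f\rangle=\frac\tau b\int|\nabla f|^2-\langle u,\Delta f\rangle-\langle k_1*(\rho-\mu_{\tau f}),\Delta f\rangle .
\]
The first term is $O(\sum t_a^2)$. Each $\Delta f_a$ has zero integral and bounded $L^1$ norm. Hence the means of the last two terms are $O(\log(2r)\sum|t_a|)$, by Lemmas \ref{le:osc} and \ref{le:count}. This proves \eqref{eq:subG}.

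Now take for the $t_a$ independent centered Gaussian variables of small variance, and integrate the exponential of \eqref{eq:subG}. This gives $\E\exp(c\sum_a\langle q,f_a\rangle^2)\le\exp(Cm\log^2(2r))$. Finally, $N_r(p_a)$ is at most a constant times a convex combination of variables $|\langle q,f_a\rangle|$, with weights which do not depend on $a$. We conclude by convexity.\qed

\subsection{A control variable}
For $L\in\cD$ we write $\ell=\log(2L)$. With $K_0$ a large constant, set $Z(p,L)=\sum_rZ_r$, where
\[
Z_r=\sum_{p'\in\cN_r\cap B(p,20L)}\bigl(N_r(p')^2-K_0\ell^2\bigr)_+\ \text{ if }r\le L,\qquad
Z_r=\Bigl(\frac Lr\Bigr)^{1/2}\sum_{p'\in\cN_r\cap B(p,20r)}N_r(p')^2\ \text{ if }r>L .
\]

\begin{lemma}\label{le:Z}
If $p_1,\ldots,p_m$ are $L$-sparse, then $\E\exp\bigl(\frac c\ell\sum_aZ(p_a,L)\bigr)\le\e^{Cm\ell}$.
\end{lemma}

\begin{proof}
For $r\le L$, the sum $\sum_aZ_r$ has at most $CmL^2$ terms. We sum over the possible sets of nonzero terms and use Proposition \ref{pr:local}. For $K_0$ large, this gives
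\[
\E\,\e^{c\sum_aZ_r}\le\bigl(1+\e^{(C-cK_0)\ell^2}\bigr)^{CmL^2}\le\e^{Cm}.
\]
For $r>L$, at most $Cm$ points $p'$ appear, each at most $m_r=C(1+\log(r/L))^2$ times. Hence
\[
\E\exp\Bigl(\frac c{m_r}\Bigl(\frac rL\Bigr)^{1/2}\sum_aZ_r\Bigr)\le\e^{Cm\log^2(2r)}.
\]
We conclude by the H\"older inequality, with weights $c/\ell$ for $r\le L$ and $cm_r(L/r)^{1/2}/\ell$ for $r>L$.
\end{proof}

\section{Anisotropy in many regions}\label{se:aniso}

For a symmetric kernel $K$ and a vector field $v$, we write
\[
[K]=\iint_{x\ne y}K(x,y)\,q(\dd x)q(\dd y)\qquad\text{and}\qquad\partial_vK=\bigl(v(x)\cdot\nabla_x+v(y)\cdot\nabla_y\bigr)K .
\]
If $K$ is continuous, then $[K]=\langle q,K*q\rangle-\sum_iK(x_i,x_i)$. We have $H=\frac12[G]$. The \emph{anisotropy} of $f$ is $A[f]=\frac12[\partial_{\nabla f}G]$. Since $\int\partial_{\nabla f}G(x,y)\dd y=f(x)-\frac1n\int f$,
\begin{equation}\label{eq:ward}
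\sum_i\nabla f(x_i)\cdot\nabla_iH=\langle q,f\rangle+A[f].
\end{equation}
Let $\mathcal A(p,L)$ be the supremum of $|A[f]|$ over the functions $f$ supported in $B(p,3L)$ whose derivatives of order $j\le50$ are bounded by $L^{-j}$. We set $\kappa=1/80$.

\begin{proposition}[The anisotropy is small]\label{pr:aniso}
If $L\in\cD$ and $p_1,\ldots,p_m$ are $L$-sparse, then
\[
\E\exp\Bigl(cL^{1/2}\sum_a\mathcal A(p_a,L)\Bigr)\le\exp\bigl(CmL^{1/2-\kappa}\bigr).
\]
\end{proposition}

The next three subsections are deterministic. We fix $p$ and a large $L$, we write $Z=Z(p,L)$, and we set
\[
\eta=L^{-1/20},\qquad R=\eta L,\qquad s\in\cD\cap(\tfrac12\eta^2L,\eta^2L],\qquad\tau=\eta^{1/2}.
\]

\subsection{Bounds on kernels}
A kernel is \emph{of order zero and size $M$} if it is supported in $|x-y|\lesssim s$, and its derivatives of order $j$ are bounded by $C_jM|x-y|^{-j}$. For $E\subset B(p,10L)$, let $|E^+|$ be the area of the $s$-neighborhood of $E$.

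\begin{lemma}\label{le:kernels}
Let $K$ be a kernel of size one.
\begin{enumerate}
\item[(i)] If $K$ is $r$-smooth with $r\le s$, and supported in $\{(x,y)\in E^2:|\Theta x-y|\lesssim r\}$ for some rotation $\Theta$, then $|\langle q,K*q\rangle|\lesssim\ell^2|E^+|/r^2+Z_r$.
\item[(ii)] If $K$ is of order zero and supported in $E^2$, then $|[K]|\lesssim\ell^2|E^+|+Z$. The same bound holds for $\rho(E)$.
\item[(iii)] If $K$ is $s$-smooth and supported in $B(p,10L)^2$, then $|\langle q,K*q\rangle|\lesssim L^{2/5}\ell^2(1+Z)$. If $f$ is $s$-smooth of size one and supported in $B(p,10L)$, then $|\langle q,f\rangle|\lesssim L^{1/5}\ell(1+Z)^{1/2}$.
\item[(iv)] For each $r>L$, let $K_r$ have size $L/r$, be $s$-smooth in $x$ and $r$-smooth in $y$, and be supported in $B(p,10L)\times B(p,15r)$. Then $\sum_{r>L}|\langle q,K_r*q\rangle|\lesssim L^{1/5}\ell(1+Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
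In (i), a partition of unity bounds the form by a sum of products $N_r(p')N_r(p'')$, in which each net point appears $O(1)$ times. For (ii), we decompose $K$ dyadically in $|x-y|$. The pieces at distance $r\ge1$ vanish on the diagonal and fall under (i). The remaining piece is bounded and has range $O(1)$. It is controlled, as is $\rho(E)$, by $\sum(1+N_1(p'))^2$, because a unit ball contains $O(1+\sum N_1)$ points, the sum being over nearby net points. For (iii) and (iv), there are $O(L^{1/5})$ points of $\cN_s$ in $B(p,20L)$, and we use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Reduction to the stress in a disc}
For $o\in B(p,4L)$, let $\zeta_o:\Sigma\to[0,1]$ be a fixed $s$-smooth function of $|x-o|$, equal to one on $B(o,R-s)$ and to zero outside $B(o,R)$. Let $\sigma$ be a traceless symmetric form on the tangent plane at $o$, with $|\sigma|\le1$, extended by zero on the normal direction. Let $v=v_{o,\sigma}$ be the gradient, rotated by a right angle, of
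\[
x\mapsto\chi\Bigl(\frac{x-o}R\Bigr)\,\sigma(x-o,x-o),
\]
where we take $\chi$ radial. The field $v$ is divergence free, supported in $B(o,3R)$, and $R$-smooth of size $R$. Its average over the rotations about the axis through $o$ is zero. Its symmetrized gradient at $o$ is traceless, and is an isomorphic linear function of $\sigma$. Define
\[
I(o,\sigma)=[\zeta_o(x)\zeta_o(y)\,\partial_vk_s]\qquad\text{and}\qquad I^*=\sup_{o,\sigma}|I(o,\sigma)| .
\]
We have $\partial_vk_s=\mathsf k_s'(|x-y|^2)\,\partial_v|x-y|^2$, and $\partial_v|x-y|^2=2(x-y)\cdot(v(x)-v(y))$ vanishes to second order on the diagonal. By \eqref{eq:kr}, $\partial_vk_s$ is of order zero and size one. Hence
\begin{equation}\label{eq:Icrude}
I^*\lesssim R^2\ell^2+Z .
\end{equation}

\begin{lemma}\label{le:reduction}
We have $\mathcal A(p,L)\lesssim R^{-2}I^*+\eta\ell^2+L^{-3/2}(1+Z)$.
\end{lemma}

\begin{proof}
Let $f$ be as in the definition of $\mathcal A$, and $w=\nabla f$. We split $G$ by \eqref{eq:scales}. For $s\le r\le L$, the kernel $\partial_wg_r$ is $s$-smooth of size $L^{-2}$ and vanishes on the diagonal. For $r>L$, it also vanishes on the diagonal, and each of its two terms has size $L^{-2}L/r$. By Lemma \ref{le:kernels} (iii) and (iv), all these contribute $O(L^{-3/2}(1+Z))$.

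Let $J=\int\zeta_o(x)^2\dd o\asymp R^2$, and $F(x,y)=J^{-1}\int\zeta_o(x)\zeta_o(y)\dd o$. Then $F=1$ on the diagonal, and $\nabla\zeta_o$ is supported in a layer of area $O(Rs)$. Therefore $(1-F)\partial_wk_s$ is of order zero and size $\eta L^{-2}$. By (ii), up to an error $O(\eta\ell^2+L^{-2}Z)$, we may replace $[\partial_wk_s]$ by
\begin{equation}\label{eq:avg}
J^{-1}\int_{B(p,4L)}[\zeta_o(x)\zeta_o(y)\,\partial_wk_s]\,\dd o .
\end{equation}
For each $o$, choose $\sigma_o=O(1)$ such that the symmetrized gradient of $v=v_{o,\sigma_o}$ at $o$ is $L^2$ times the traceless part of the Hessian of $f$ at $o$. On $B(o,2R)^2$, the function
\[
\partial_w|x-y|^2-L^{-2}\partial_v|x-y|^2-\Delta f(o)|x-y|^2
\]
vanishes to second order on the diagonal. Its Hessian at $(o,o)$ is zero, and its derivatives of order $j\ge3$ are $O(L^{-j})$. After multiplication by $\zeta_o(x)\zeta_o(y)\mathsf k_s'$, it is of order zero and size $R/L^3$. By (ii), it contributes $O(\eta\ell^2+L^{-3/2}Z)$ to \eqref{eq:avg}. The term with $\partial_v$ contributes $O(R^{-2}I^*)$.

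There remains the term with $\Delta f(o)$. By \eqref{eq:kr}, the kernel $|x-y|^2\mathsf k_s'$ is $s$-smooth of size one, and equals $-1/(4\pi)$ on the diagonal. By (i) and (iii), and since $\int\zeta_o^2\,\dd x=J$,
\[
[\zeta_o(x)\zeta_o(y)|x-y|^2\mathsf k_s']=\frac J{4\pi}+O\bigl(L^{1/5}\ell^2(1+Z)\bigr).
\]
The main term disappears from \eqref{eq:avg} because $\int\Delta f=0$. The error contributes $O(L^{-3/2}(1+Z))$.
\end{proof}

\subsection{Twisting and straining}
Fix $(o,\sigma)$ and write $\zeta=\zeta_o$, $v=v_{o,\sigma}$, $I=I(o,\sigma)$. The \emph{twist} draws a uniform rotation $\Theta$ about the axis through $o$, then applies it to each particle $x_i$, independently, with probability $\zeta(x_i)$. The \emph{strain} applies to all the particles the flow $\Phi$ of $v$ at time $\pm\tau$. A \emph{move} is a strain, preceded or not by the twist, so that there are four moves. Since $\zeta$ is radial and $v$ is divergence free, each move is a Markov kernel which preserves the volume of $\Sigma^n$. Let $\delta H$ be the expected change of $H$ under the move, for a given initial configuration.

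\begin{lemma}\label{le:moves}
If $Z\le L$ and $|I|\ge\frac12\eta^{1/4}R^2$, then one of the four moves has $\delta H\le-2L^{3/2}$.
\end{lemma}

\begin{proof}
Consider a move with twist. For a kernel $g$, let $\mathcal Mg(x,y)$ be the mean of $g$ at the images of two distinct particles located at $x$ and $y$. Given $\Theta$, the particles move independently and the area is preserved. So $\mathcal MG$ has zero average in each variable, and $\delta H=\frac12[\mathcal MG-G]$. Let $E=\{x:||x-o|-R|\lesssim s\}$ be the boundary layer, for which $|E^+|\lesssim\eta R^2$. We call \emph{negligible} any quantity which is $O(\eta R^2\ell^3)$, that is $O(L^{1.85}\ell^3)$. By Lemma \ref{le:kernels} (ii), $\ell\rho(E)$ is negligible.

\emph{Step 1. Scales $r\ge s$.} For $r\le L$, the kernel $\mathcal Mg_r-g_r$ falls under (iii). For $r>L$, it is the sum of two first differences, which fall under (iv), and of a second difference of size $(L/r)^2$, which falls under (iii). The diagonal values are $O(\min(1,L^2/r^2))$ and vanish outside $E$. The total is $O(L^{7/5}\ell^3+\ell\rho(E))$, which is negligible.

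\emph{Step 2. Mixed terms.} We split $\mathcal Mk_s$ and $k_s$ according to the weights $\zeta(x)\zeta(y)$, $(1-\zeta(x))(1-\zeta(y))$, and the two mixed weights. The mixed terms are supported in $E^2$. We write $k_s=k_1+\sum_{r<s}g_r$. For each $\Theta$, the terms with $g_r$ fall under (i), and their diagonal parts sum to $O(\ell\rho(E))$.

In $\mathcal Mk_1$, the mean over $\Theta$ of $k_1(\Phi\Theta x,\Phi y)$ is $O(1/R)$ on $E^2$, since the logarithm is integrable along a circle. It vanishes unless $|x-o|-|y-o|=O(1)$. By the Schur test over unit cells, it contributes $O(\sum(1+N_1(p'))^2)$, the sum being over the net points near $E$. In the mixed part of $-k_1$, the particle--particle terms are nonpositive, and the other terms are $O(\rho(E)+|E^+|)$. So the mixed terms are bounded above by a negligible quantity.

\emph{Step 3. Pure terms.} By the Taylor formula, $k_s(\Phi x,\Phi y)-k_s\mp\tau\partial_vk_s$ is of order zero and size $\tau^2=\eta$. It is supported in $B(o,4R)^2$, and is negligible by (ii). The same is true after rotating both variables by $\Theta$. The mean of $\partial_vk_s(\Theta x,\Theta y)$ over $\Theta$ is zero, because $v$ averages to zero. Denoting $I'=[(1-\zeta(x))(1-\zeta(y))\partial_vk_s]$, we have proved that
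\[
\delta H\le\pm\tfrac\tau2I'+C\eta R^2\ell^3\qquad\text{with the twist.}
\]
Without the twist, the same computation with $\zeta$ replaced by zero gives $\pm\frac\tau2[\partial_vk_s]$ as main term. By (ii), $[\partial_vk_s]-I'-I$ is negligible. Hence
\[
\delta H\le\pm\tfrac\tau2(I'+I)+C\eta R^2\ell^3\qquad\text{without the twist.}
\]
One of $|I'|$ and $|I'+I|$ is at least $|I|/2$. So one move has $\delta H\le-\frac18\eta^{3/4}R^2+C\eta R^2\ell^3$. This suffices for large $L$, since $\eta^{3/4}R^2=L^{1.8625}$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:aniso}}
For bounded $L$, the decomposition \eqref{eq:scales} and the proof of Lemma \ref{le:kernels} give $\mathcal A\lesssim1+Z$, and we conclude by Lemma \ref{le:Z}. Let $L$ be large, and let $Z^a$ and $I^*_a$ refer to the center $p_a$. Let $\mathcal B_a$ be the event that $Z^a\le L$ and $I_a^*\ge\eta^{1/4}R^2$. Note that $\eta^{1/4}=L^{-\kappa}$. By Lemma \ref{le:reduction} and \eqref{eq:Icrude},
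\begin{equation}\label{eq:Asplit}
\mathcal A(p_a,L)\lesssim L^{-\kappa}+\ell^2\mathbf 1_{\mathcal B_a}+\ell^2Z^a/L .
\end{equation}
When $Z^a\le L$, the function $I$ is $L^C$-Lipschitz in $(o,\sigma)$. So there is a deterministic list of $L^C$ moves such that, on $\mathcal B_a$, one of them has $\delta H\le-2L^{3/2}$.

Let $T\subset\{1,\ldots,m\}$. On $\bigcap_{a\in T}\mathcal B_a$, apply such a move near each $p_a$, $a\in T$, independently. Let $\delta q_a$ be the mean change of $q$ caused by the $a$-th move. The total expected change of energy is
\[
\sum_a\delta H_a+\sum_{a<a'}\langle\delta q_a,G*\delta q_{a'}\rangle .
\]
The measure $\delta q_a$ has zero mass and is supported in $B(p_a,5L)$. By (iii), its integral against an $L$-smooth function of size one is $O(L^{7/10}\ell)$. On the product of the two supports, $G$ is $L$-smooth of size $L^2/|p_a-p_{a'}|^2$, up to functions of one variable. By sparsity, the cross terms sum to $O(|T|L^{7/5}\ell^2)$. So the expected change is at most $-|T|L^{3/2}$.

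For a fixed volume preserving kernel $x\mapsto x'$, we have $\E\,\e^{-b(H(x')-H(x))}=1$. By the Jensen and Markov inequalities, $\P(\delta H\le-t)\le\e^{-bt}$. A union bound over the lists gives
\[
\P\Bigl(\bigcap_{a\in T}\mathcal B_a\Bigr)\le\bigl(L^C\e^{-bL^{3/2}}\bigr)^{|T|}.
\]
Expanding the product, we get $\E\prod_a(1+\e^{CL^{1/2}\ell^2}\mathbf 1_{\mathcal B_a})\le2^m$. By Lemma \ref{le:Z} and the Jensen inequality, $\E\exp(C\ell^2L^{-1/2}\sum_aZ^a)\le\e^{Cm}$. We conclude with \eqref{eq:Asplit} and the Cauchy--Schwarz inequality.\qed

\section{Coupling : proof of Theorem \ref{th:coupling} and Corollary \ref{co:smooth}}\label{se:coupling}

\begin{proposition}[Multipoint coupling]\label{pr:coupling}
There is a coupling of the gas with $V$ such that $\nu=-\Delta(U-V)$ satisfies, for all $L\in\cD$ and all $L$-sparse $p_1,\ldots,p_m$,
\[
\E\exp\Bigl(cL^{1/2}\sum_a\|\nu\|_{p_a,L}\Bigr)\le\exp\bigl(CmL^{1/2-\kappa}\bigr).
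\]
\end{proposition}

\subsection{The dynamics}
Consider the diffusion with generator $\frac1b\Delta-\nabla H\cdot\nabla$, on the configurations of distinct points. On this set, $H$ is bounded below, tends to infinity at collisions, and $\Delta H$ is constant. So $H$ is a Lyapunov function and there is no collision. The diffusion is reversible for the gas. We take a stationary version indexed by $t\in\R$, driven by the tangential projections of independent Brownian motions $B_i$ in $\R^3$. By the It\^o formula and \eqref{eq:ward},
\[
\dd\langle q_t,f\rangle=\Bigl(-\langle q_t,f\rangle-A_t[f]+\frac1b\langle q_t,\Delta f\rangle\Bigr)\dd t+\sqrt{\frac2b}\sum_i\nabla f(x_i)\cdot\dd B_i .
\]
All the modes relax at the same rate. Therefore
\begin{equation}\label{eq:duhamel}
\langle q_0,f\rangle=\int_{-\infty}^0\e^t\Bigl(-A_t[f]+\frac1b\langle q_t,\Delta f\rangle\Bigr)\dd t+\sqrt{\frac2b}\int_{-\infty}^0\e^t\sum_i\nabla f(x_i)\cdot\dd B_i .
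\end{equation}

\subsection{Spreading the noise}
The next lemma is a local form of the comparison between the Wasserstein distance and the $H^{-1}$ norm of \cite{Pey}.

\begin{lemma}\label{le:plan}
There is a partition of $\Sigma\times[0,1]$ into sets $C_1,\ldots,C_n$ of measure one, depending measurably on the configuration, such that for every smooth $g:\Sigma\to\R^3$, with $u=S_1U$,
\[
\sum_i\int_{C_i}|g(x_i)-g(y)|^2\,\dd y\,\dd\theta\lesssim\int|\nabla g|^2|\nabla u|^2\dd x+\sum_i\sup_{B(x_i,1)}|\nabla g|^2 .
\]
\end{lemma}

\begin{proof}
For $0\le t\le1$, let $\rho_t=1-t\Delta u=1-t+t\,s_1*\rho$. For $t<1$, the flow $T_t$ of $\nabla u/\rho_t$ sends $\dd y$ to $\rho_t\,\dd x$. Since $\rho_t\ge1-t$, the Cauchy--Schwarz inequality gives
\[
\int\Bigl(\int_0^1|\partial_t\,g(T_ty)|\,\dd t\Bigr)^2\dd y\le2\int_0^1\sqrt{1-t}\int\frac{|\nabla g|^2|\nabla u|^2}{\rho_t}\,\dd x\,\dd t\le4\int|\nabla g|^2|\nabla u|^2\dd x .
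\]
Taking $g(x)=x$ shows that $T_1=\lim_{t\to1}T_t$ exists almost everywhere. It sends $\dd y$ to $\rho_1\,\dd x$. For each $y$, cut $[0,1]$ into consecutive intervals of lengths $s_1(T_1y,x_i)/\rho_1(T_1y)$, and put the $i$-th interval in $C_i$. Then $C_i$ has measure one, and $|T_1y-x_i|<1$ on $C_i$.
\end{proof}

Let $C_i(t)$ be the partition at time $t$, and $\Pi_t$ the orthogonal projection of $L^2(\Sigma\times[0,1])$ onto the span of the $\mathbf 1_{C_i(t)}$. Let $W'$ be an independent cylindrical Brownian motion on $L^2(\Sigma\times[0,1];\R^3)$. By the L\'evy characterization,
\[
\dd W=\sum_i\mathbf 1_{C_i(t)}\dd B_i+(1-\Pi_t)\dd W'
\]
defines a cylindrical Brownian motion, and $\dd B_i$ is the integral of $\dd W$ over $C_i(t)$. Define $V$, with zero average, by
\[
\langle-\Delta V,f\rangle=\sqrt{\frac2b}\int_{-\infty}^0\e^t\langle\nabla f,\dd W\rangle .
\]
The right-hand side is Gaussian with variance $\frac1b\int|\nabla f|^2$. So $V$ has covariance $G/b$. We couple it with the configuration at time zero.

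\subsection{Proof of Proposition \ref{pr:coupling}}
We use the definition of $\|\cdot\|_{p,L}$, convexity, and a sum over $2^m$ signs. It is then enough to bound $\E\exp(cL^{1/2}\langle\nu,f\rangle)$ for $f=\sum_af_a$, where each $f_a$ is as in the definition of $\mathcal A(p_a,L)$. By \eqref{eq:duhamel}, $\langle\nu,f\rangle$ is the sum of the drift integral and of a stochastic integral $M$. We treat them separately.

We have $|\langle q,\Delta f_a\rangle|\lesssim L^{-2}(\ell+Z^a)$. By the Jensen inequality for the probability measure $\e^t\dd t$ and by stationarity, the exponential moment of the drift integral is at most the one of the integrand at time zero. Proposition \ref{pr:aniso} and Lemma \ref{le:Z} bound it as required.

The bracket of $M$ is $\frac2b\int_{-\infty}^0\e^{2t}Y_t\,\dd t$, where $Y_t$ is the left-hand side of Lemma \ref{le:plan} for $g=\nabla f$. Here $|\nabla g|\lesssim L^{-2}$. By \eqref{eq:scales}, we have $|\nabla u(x)|\lesssim\sum_rr^{-1}\sum_{p'\in\cN_r\cap B(x,5r)}N_r(p')$. By the Cauchy--Schwarz inequality with weights $1/r$,
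\[
\int_{B(p_a,4L)}\bigl(|\nabla u|^2\dd x+\dd\rho\bigr)\lesssim L^2\ell^2+LZ^a,\qquad\text{so that}\qquad Y\lesssim\sum_a\bigl(L^{-2}\ell^2+L^{-3}Z^a\bigr).
\]
Now $\E\,\e^{\lambda M}\le(\E\,\e^{2\lambda^2\langle M\rangle})^{1/2}$. For $\lambda=cL^{1/2}$, this is at most $\e^{Cm}$, by the Jensen inequality, stationarity, and Lemma \ref{le:Z}.\qed

\subsection{Proof of Theorem \ref{th:coupling} and Corollary \ref{co:smooth}}\label{ss:deduce}

Let $L=\varepsilon\sqrt{n/4\pi}$, so that $L\asymp N^{1/2}$. If $L\in\cD$, then $S_L(U-V)=\sum_{r\ge L}g_r*\nu$. Otherwise the first term is replaced by a kernel with the same properties. In both cases,
\begin{equation}\label{eq:sumnu}
\sup_{B(x,L)}|S_L(U-V)|\lesssim\sum_{r>L/2}\ \sum_{p\in\cN_r\cap B(x,10r)}\|\nu\|_{p,r}.
\end{equation}
We apply Proposition \ref{pr:coupling} with $m=1$ to each term, and the H\"older inequality with weights proportional to $(L/r)^{1/2}$. The left-hand side of \eqref{eq:sumnu}, multiplied by $cL^{1/2}$, then has an exponential moment at most $\exp(CL^{1/2-\kappa})$. The Markov inequality gives the estimate of Theorem \ref{th:coupling}, and a union bound gives its last sentence.

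Proposition \ref{pr:coupling} also shows that for $r\in\cD$ large and $p_1,\ldots,p_m$ which are $r$-sparse,
\begin{equation}\label{eq:tail}
\P\bigl(\|\nu\|_{p_a,r}>r^{-\kappa/2}\text{ for all }a\bigr)\le\exp(-mr^{2/5}).
\end{equation}
In particular, with probability tending to one,
\begin{equation}\label{eq:uniform}
\|\nu\|_{p,r}\le r^{-\kappa/2}\qquad\text{for all }r\ge\tfrac12(\log n)^3\text{ and all }p\in\cN_r .
\end{equation}

For Corollary \ref{co:smooth}, let $L\in\cD$ be within a factor two of $\varepsilon\sqrt n$. Let $z$ stay in a compact subset of $\C$. Let $\pi_z$ be the Gaussian kernel centered at $z$, viewed as a probability density on $\Sigma$. At distance $t$ from $z$, it is $L$-smooth of size $L^{-2}(1+t/L)^{-10}$. Hence $k_L*\pi_z$ is $L$-smooth of size $(1+t/L)^{-10}$ there. By \eqref{eq:sumnu} and \eqref{eq:uniform},
\[
\langle U-V,\pi_z\rangle=\langle S_L(U-V),\pi_z\rangle+\langle\nu,k_L*\pi_z\rangle=O(L^{-\kappa/2}).
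\]
So $X_n^\varepsilon-h^\varepsilon\to0$ in probability, locally uniformly. The convergence of the measures follows from the Gaussian case, see \cite{Ber}. For the metrics, we use the Gaussian result of Section \ref{ss:lqg}. Since $D_h$-bounded sets are bounded, nearly minimizing paths between points of a compact set stay in a larger compact set with probability close to one, for both weights. On this set the ratio of the weights tends to one.\qed

\section{Metric : proof of Theorem \ref{th:metric}}\label{se:metric}

Let $D$ be the distance of $\e^{\xi X}\dd s$ on $\Sigma$, so that $D=\sqrt{n/4\pi}\,D_n$. Let $D_*=n^{\xi Q/2}D_h^{\S}$, viewed on $\Sigma$. We have to compare $D$ and $D_*$ up to constant factors, with an additive error $o(n^{\xi Q/2})$.

\subsection{Annuli}
Let $\psi_{x,r}:\C\to\Sigma$ be an inverse stereographic projection with $\psi_{x,r}(0)=x$ and $|\psi_{x,r}'(0)|=r$. We only use $r\le n^{1/4}$ and $|z|\le8$, where it is nearly a dilation. For a length metric $\mathfrak d$, let $\mathrm{ac}_{\mathfrak d}(x,r)$ be the distance between the images of the circles $|z|=1$ and $|z|=2$. Let $\mathrm{ar}_{\mathfrak d}(x,r)$ be the infimum of the lengths of the Jordan curves which surround $x$ in the image of $\{3<|z|<4\}$. Given large constants $A$ and $M$, we say that
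\begin{itemize}
\item the pair $(x,r)$ is \emph{good} if $\mathrm{ar}_{D_*}(x,r)\le A\,\mathrm{ac}_{D_*}(x,r)$;
\item the point $y\in\cN_1$ is \emph{tame} if the oscillation of $S_1h$ on $B(y,5)$ is at most $M$, and
\[
\mathrm{ar}_{D_*}(y,1)\le M\e^{\xi S_1h(y)},\qquad\mathrm{ac}_{D_*}(y,1)\ge M^{-1}\e^{\xi S_1h(y)}.
\]
\end{itemize}
By Section \ref{ss:lqg}, the pull-back by $\psi=\psi_{x,r}$ of the length element of $D_*$ is within a constant factor of the one of $r^{\xi Q}D_{h\circ\psi}$. So these events have probability tending to one as $A,M\to\infty$, uniformly in $n$, $x$, $y$ and $r$. They are determined by $h\circ\psi$ modulo constants, in a relatively compact open subset of $\{\frac12<|z|<8\}$ and of $\{|z|<8\}$ respectively. The next lemma is a variant of \cite[Lemma 3.1]{GMl}.

\begin{lemma}[Gaussian decoupling]\label{le:gauss}
Let $O'\Subset O\subset\C$ be bounded domains, and let $\pi>0$. There is $\pi'>0$ with the following property. Let $\psi_1,\ldots,\psi_J$ be charts as above such that the sets $\psi_j(O)$ are disjoint. Let $E_j$ be an event determined by $h\circ\psi_j$ on $O'$ modulo constants, with $\P(E_j)\le\pi'$. Then $\P(\bigcap_jE_j)\le\pi^J$.
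\end{lemma}

\begin{proof}
On $O$, write $h\circ\psi_j=\mathring h_j+\mathfrak h_j$. The $\mathring h_j$ are independent Dirichlet free fields, independent of the harmonic functions $\mathfrak h_j$. Let $\mathrm{osc}_j$ be the oscillation of $\mathfrak h_j$ on a fixed connected compact neighborhood of $\overline{O'}$ in $O$.

By the mean value property, $\mathfrak h_j(z)-\mathfrak h_j(z_0)$ is a conditional expectation of $\langle h\circ\psi_j,\operatorname{div}F_z\rangle$. Here $F_z$ is a vector field supported in $O$, bounded in $L^2$ locally uniformly in $z$. Since the sets $\psi_j(O)$ are disjoint, the Gaussian vector $(\mathfrak h_j(z)-\mathfrak h_j(z_0))_j$ has a bounded covariance operator. Moreover $\mathrm{osc}_j^2$ is at most a constant times an average over $z$ of $(\mathfrak h_j(z)-\mathfrak h_j(z_0))^2$. By the Jensen inequality, $\E\exp(c\sum_{j\in T}\mathrm{osc}_j^2)\le C^{|T|}$ for all $T$.

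Take $t$ large, so that $\P(\mathrm{osc}_j\le t)\ge\frac12$. On $\{\mathrm{osc}_j\le t\}$, the Cameron--Martin theorem compares the conditional law of $h\circ\psi_j$ on $O'$, modulo constants, with the law of $\mathring h_j$. The densities in both directions have second moments at most $C_t$. Two applications of the Cauchy--Schwarz inequality give $\P(E_j\mid\mathfrak h)\le C_t'\,\pi'^{1/4}$ on this event. Hence
\[
\P\Bigl(\bigcap_jE_j\Bigr)\le2^J\bigl(C\e^{-ct^2}\bigr)^{J/2}+\bigl(C_t'\,\pi'^{1/4}\bigr)^{J/2}.
\]
We choose $t$ large, then $\pi'$ small.
\end{proof}

\subsection{Defects and bad points}
Fix $\delta>0$ with $2\delta<\min(\frac14,\frac12\xi(Q-2))$, and fix $K>\max(10,1/\delta)$. Let $L_0$ be large, $L_{k+1}=L_k^{3/2}$, and let $k_*$ be the first index with $L_{k_*}\ge n^\delta$. The \emph{points of level $k$} are those of $\cN_{L_k/5}$. A point $x$ of level zero is \emph{defective} if one of the following holds:
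\begin{enumerate}
\item[(a)] $\|\nu\|_{p,r}>M$ for some $r\le L_0$ and some $p\in\cN_r\cap B(x,L_0)$;
\item[(b)] some $y\in\cN_1\cap B(x,L_0)$ is not tame, or has $\rho(B(y,4))>M$.
\end{enumerate}
A point $x$ of level $k$, with $1\le k\le k_*$, is \emph{defective} if one of the following holds:
\begin{enumerate}
\item[(c)] $\|\nu\|_{p,r}>r^{-\kappa/2}$ for some $r\in(L_{k-1},L_k]$ and some $p\in\cN_r\cap B(x,L_k)$;
\item[(d)] for some point $x'\in B(x,L_k)$ of level $k-1$, the pair $(x',r)$ fails to be good for at least half of the scales $r\in\{100^j:j\in\mathbb N\}\cap[10^3L_{k-1},10^{-3}L_k]$.
\end{enumerate}
The sets $\cS_k$ of \emph{bad} points are defined by induction. A point $x$ of level $k$ is bad if it is defective, or if $k\ge1$ and $B(x,L_k)$ contains two points of $\cS_{k-1}$ at distance more than $200L_{k-1}$.

\begin{lemma}\label{le:bad}
One can choose $A$, $L_0$ and $M$, independent of $n$, such that $\P(x\in\cS_k)\le2L_k^{-K}$ for all $k\le k_*$ and all $x$ of level $k$.
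\end{lemma}

\begin{proof}
A bad point is the root of a binary tree of bad points whose leaves are defective. The two children of a node of level $k$ are as in the definition of $\cS_k$. The defects below such a node are located within distance $3L_k$ of it. So two defects whose last common ancestor has level $j+1$ are at distance at least $190L_j$. A ball of radius $t\ge L_k$ therefore contains at most $2(\log t/\log L_k)^2$ defects of level $k$, because $\log2/\log\frac32<2$. It follows that the defects of level $k$ form an $r$-sparse family for every $r\le L_k$.

Fix a tree. For each leaf, specify its defect: the type, the location, the scale in (a) and (c), and the set of scales in (d). There are at most $L_k^5$ choices for a leaf of level $k$. We group the leaves in classes as follows.
\begin{itemize}
\item Type (c) at a given scale $r$. By \eqref{eq:tail}, $m$ such defects have probability at most $\exp(-mr^{2/5})$.
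\item Type (d). The annuli involved are disjoint, and a leaf of level $k$ has at least $c\log L_k$ of them. By Lemma \ref{le:gauss}, the probability is at most $\prod\pi^{c\log L_k}$, where $\pi\to0$ as $A\to\infty$.
\item Type (a) at a given scale, and each of the two cases of (b). We use Proposition \ref{pr:coupling}, Lemma \ref{le:gauss} and Proposition \ref{pr:local} respectively. Then $m$ such defects have probability at most $\pi_0^m$, where $\pi_0\to0$ as $M\to\infty$, for fixed $L_0$.
\end{itemize}
We combine the classes by the H\"older inequality. The weight is $c/\log^2(2r)$ for the class of type (a) or (c) at scale $r$, and $1/4$ for each of the other three. Choose $A$, then $L_0$, then $M$, large enough. After summing over the specifications, the probability that all the leaves are defective is at most the product over the leaves of $L_k^{-K}$, where $k$ is the level of the leaf.

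Let $w_k$ be the supremum over $x$ of the sum of these products over the trees with root $x$ of level $k$. Then $w_0\le L_0^{-K}$, and
\[
w_{k+1}\le L_{k+1}^{-K}+C(L_{k+1}/L_k)^4w_k^2=L_k^{-3K/2}+CL_k^2w_k^2 .
\]
By induction $w_k\le2L_k^{-K}$, for $L_0$ large.
\end{proof}

Since $K\delta>1$, the set $\cS_{k_*}$ is empty with probability tending to one. We work from now on on this event, intersected with \eqref{eq:uniform}. The next two subsections are deterministic. Define the open sets
\[
\Omega_k=\bigcup_{k\le j<k_*}\ \bigcup_{x\in\cS_j}B(x,10L_j+10L_k),\qquad\text{so that}\quad\Omega_{k_*}=\varnothing .
\]
For a $D_*$-rectifiable path $P$, let $\mathrm{len}_*(P)$ be its length, and $\mathrm{cost}_k(P)$ its length outside $\Omega_k$.

\subsection{Bypassing the islands}

\begin{lemma}\label{le:islands}
Let $k<k_*$ and $\eta_k=CA/\log L_k$. For each $D_*$-rectifiable path $P$, there is a path $P'$ whose endpoints are within distance $L_{k+1}$ of those of $P$, such that
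\[
\mathrm{cost}_{k+1}(P')\le(1+\eta_k)\,\mathrm{cost}_k(P).
\]
If moreover $P$ avoids $\Omega_{k+1}$, then $P'$ avoids $\Omega_k$ and $\mathrm{len}_*(P')\le(1+\eta_k)\,\mathrm{len}_*(P)$.
\end{lemma}

\begin{proof}
Call $x\in\cS_k$ \emph{isolated} if $B(x,20L_k)\not\subset\Omega_{k+1}$. In that case $B(x,L_{k+1})$ meets none of the balls of level $j>k$ in $\Omega_k$. Moreover, the point of level $k+1$ closest to $x$ is not bad. This has two consequences. First, all the points of $\cS_k\cap B(x,0.9L_{k+1})$ are within $200L_k$ of $x$. Second, $(x,r)$ is good for at least $c\log L_k$ of the scales $100^j\in[10^3L_k,10^{-3}L_{k+1}]$.

Choose a maximal set of isolated points at mutual distances more than $200L_k$. For $x$ in this set, call $B(x,220L_k)$ its \emph{island}, and $B(x,L_{k+1}/10)$ its \emph{disc}. The discs are disjoint. Each disc meets $\Omega_k$ only inside its island, and $\Omega_k$ is contained in the union of $\Omega_{k+1}$ and of the islands.

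If an endpoint of $P$ is in a disc, remove the part of $P$ between this endpoint and the last exit from the disc. If both endpoints are in the same disc, take for $P'$ a constant path on its boundary. We may thus assume that the endpoints are outside the discs.

If $P$ meets the island of $x$, then it crosses all the good annuli around $x$. They are disjoint, lie in the disc, and avoid $\Omega_k$. Take the good scale with the smallest $\mathrm{ac}_{D_*}(x,r)$. It provides a loop around the island, whose length is at most $\eta_k$ times the cost of $P$ in the disc. Now follow $P$. On reaching one of these loops, follow the loop to the last point where $P$ meets it, and continue along $P$. The resulting path $P'$ avoids the islands. It consists of arcs of $P$, and of arcs of loops which avoid $\Omega_k$ and have total length at most $\eta_k\,\mathrm{cost}_k(P)$. Both claims follow.
\end{proof}

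The sequence $\log L_k$ grows geometrically, so that $\prod_k(1+\eta_k)\le C$, uniformly in $n$.

\subsection{Comparison away from the islands}

\begin{lemma}\label{le:chain}
\textup{(i)} If $P$ avoids $\Omega_0$, then there is a path $P'$ with $D$-length at most $C\,\mathrm{len}_*(P)$. \textup{(ii)} If $P$ is a nonconstant piecewise $\mathcal C^1$ path, then there is a path $P'$ such that $\mathrm{cost}_0(P')$ is at most $C$ times the $D$-length of $P$. In both cases, the endpoints of $P'$ are within distance $10$ of those of $P$.
\end{lemma}

\begin{proof}
Let $z\notin\Omega_0$, and let $y$ be the point of $\cN_1$ closest to $z$. For each $k\le k_*$, no point of level $k$ in $B(z,10L_k)$ is defective. Hence $y$ is tame and $\rho(B(y,4))\le M$. Moreover, by \eqref{eq:scales} and \eqref{eq:uniform},
\[
\sup_{B(y,5)}|S_1(X-h)|\lesssim M\log L_0+\sum_rr^{-\kappa/2}\le C .
\]
Set $\lambda=\e^{\xi S_1h(y)}$. We have $X=S_1X-\sqrt{2\pi b}\,k_1*q\le S_1X+C$. Using a round circle, we get $\mathrm{ar}_D(y,1)\lesssim\lambda$. For the lower bound, let $t_i=|x_i-y|$. At distance $t\le3$ from $y$,
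\[
X\ge S_1h(y)-C-C\sum_{i:\,t_i<4}\bigl(1+\log_+(1/|t-t_i|)\bigr).
\]
The sum has at most $M$ terms. Integrating in $t$ and using the Jensen inequality, we get $\mathrm{ac}_D(y,1)\gtrsim\lambda$. Since $y$ is tame, we conclude that
\begin{equation}\label{eq:unit}
\mathrm{ar}_D(y,1)\lesssim\mathrm{ac}_{D_*}(y,1)\qquad\text{and}\qquad\mathrm{ar}_{D_*}(y,1)\lesssim\mathrm{ac}_D(y,1).
\end{equation}

We now explore $P$. From a current point $z\notin\Omega_0$, take a nearly shortest loop $\Gamma$ around $y$, for $D$ in case (i) and for $D_*$ in case (ii). Follow $P$ until it hits $\Gamma$, and stop if $P$ ends before. This part of $P$ crosses the inner annulus, so by \eqref{eq:unit} it pays for the length of $\Gamma$. From a current point in $\Omega_0$, which occurs only in case (ii), follow $P$ until it leaves $\Omega_0$ or ends. This arc can be replaced by a $D_*$-rectifiable arc with the same endpoints and arbitrarily small cost.

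We maintain a connected union of such loops and arcs. It contains the current point, and it either contains the starting point or has a loop which surrounds it. An arc is simply added. A new loop $\Gamma$ surrounds the current point. If it meets the union, we add it. Otherwise it surrounds the whole union, hence the starting point, and we replace the union by $\Gamma$. The exploration has finitely many steps, and we take for $P'$ a simple path in the final union.
\end{proof}

\subsection{End of the proof}
Let $x,y\in\Sigma$. Start from a $D_*$-geodesic between them. Apply the second part of Lemma \ref{le:islands} for $k=k_*-1,\ldots,0$, then Lemma \ref{le:chain} (i). We get points $x',y'$ within distance $CL_{k_*}$ of $x,y$ such that
\[
D(x',y')\le CD_*(x,y).
\]
Conversely, start from a nearly shortest path for $D$. Apply Lemma \ref{le:chain} (ii), then the first part of Lemma \ref{le:islands} for $k=0,\ldots,k_*-1$. Since $\mathrm{cost}_{k_*}=\mathrm{len}_*$, we get points $x'',y''$ within distance $CL_{k_*}$ of $x,y$ such that
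\[
D_*(x'',y'')\le CD(x,y).
\]
It remains to show that, in probability, all the balls of radius $CL_{k_*}\le Cn^{3\delta/2}$ have diameter $o(n^{\xi Q/2})$ for both metrics. For $D_*$ this is the uniform continuity of $D_h^{\S}$.

For $D$, let $L\in\cD\cap[(\log n)^3,2(\log n)^3)$. By Proposition \ref{pr:local} and a union bound, with probability tending to one, $N_r(p)\lesssim\sqrt{\log n}$ for all $r\le L$ and $p\in\cN_r$. Thus $S_1X-S_LX=o(\log n)$ uniformly. By \eqref{eq:uniform}, $S_LX-S_Lh=o(1)$ uniformly. The smooth Gaussian field $S_Lh$ has variance at most $\frac12\log n+C$, and its oscillations on unit balls have Gaussian tails. A union bound over $O(n)$ balls shows that its maximum is at most $(1+o(1))\log n$. Therefore
\[
\max X\le\max S_1X+C\le(1+o(1))\log n .
\]
Using round geodesics, the diameters are at most $n^{3\delta/2+\xi+o(1)}$. This is $o(n^{\xi Q/2})$ by the choice of $\delta$. The proof of Theorem \ref{th:metric} is complete.\qed

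\section{Discussion about the multiplicative constant}\label{se:discussion}

The constant in Theorem \ref{th:metric} is lost at scales of order one. There the potential is not Gaussian, and \eqref{eq:unit} compares the two metrics only up to a factor. The losses at all the larger scales are summable.

\begin{openproblem}[Convergence without smoothing]
For which $\beta>0$ is there a constant $c_{\beta,\gamma}$ such that $n^{(1-\xi Q)/2}D_n$ converges in law to $c_{\beta,\gamma}D_h^{\S}$?
\end{openproblem}

Heuristically, $c_{\beta,\gamma}$ should be a functional of the microscopic law of the gas, and could differ between two coexisting phases. A positive answer would then require information on the infinite volume limits of the gas, in the direction of \cite{BL}. None of the results above needs such information.

\end{document}
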